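\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\Cen}{\mathrm{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title[The modular isomorphism problem for large primes]
{The modular isomorphism problem for groups of order $p^{r}$
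when $p$ is large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group of order $p^{r}$ is shown to be determined by its group algebra
over the field with $p$ elements whenever $p>2r^{3}$. Thus for each $r$,
the modular isomorphism problem for groups of order $p^{r}$ has a positive
answer for all but finitely many primes. The proof uses double action
modules, partial augmentations of logarithms of units, and automorphisms
obtained from $q$-exponential series.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}

The subject of this paper is the modular isomorphism problem, which asks
whether a finite $p$-group $G$ is determined by its group algebra $\FF_pG$.
For its history we refer to the survey \cite{Mar}. For $p=2$,
Garc\'{\i}a-Lucas, Margolis and del R\'{\i}o \cite{GMR} found
counterexamples, the smallest of order $2^{9}$. For odd $p$ the problem is
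open.

Arranged by the order of the group, a positive answer is known for order at
most $p^{4}$ by Passman \cite{Pas}, and for order $p^{5}$ by Salim and
Sandling \cite{SaSa}. Beyond that there are computer verifications for small
primes and results on special classes of groups. Closest to ours is a theorem
of Tuzzolo \cite{Tuz} on groups with short Jennings series. For large $p$ it
covers those groups of order $p^{r}$ whose exponent divides $p^{2}$ and whose
derived subgroup has exponent dividing $p$. We need no assumption on the
structure of the group.

\begin{theorem*}
Let $G$ be a group of order $p^{r}$, where $p>2r^{3}$. If $H$ is a group with
$\FF_pH\cong\FF_pG$, then $H\cong G$.
\end{theorem*}

The bound is not meant to be sharp. We do not settle the problem for a fixed
odd prime and groups of arbitrary order.

Call an isomorphism $kH\to kG$ graded, with kernel $N\trianglelefteq G$, if it
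maps each element of $H$ into the span of a coset of $N$. Every isomorphism is
graded with kernel $G$, and the plan is to shrink the kernel. After some
preliminaries in Section~\ref{Sec:log}, we show in Section~\ref{Sec:two} that
a kernel of class at most two is small enough. Section~\ref{Sec:ref} gives a
criterion for passing to a kernel of index $p$ in $N$: certain derivations
have to be integrable. In Section~\ref{Sec:thin} this reduces $N$ to a central
product of groups with cyclic derived subgroups. The automorphisms needed to
go on are constructed in Section~\ref{Sec:exp}. In Section~\ref{Sec:end}, a
congruence for partial augmentations shows that they suffice.

Several techniques are borrowed. Double action modules and division by
$\zeta-1$ in a cyclotomic quotient of $\ZZ_pG$ are familiar from Weiss
\cite{Wei} and Roggenkamp--Scott \cite{RoSc}. Counting homomorphisms is due to
Lov\'asz \cite{Lov}, and the tangent space argument of Section~\ref{Sec:ref}
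is of the kind used by Richardson \cite{Ric}. Section~\ref{Sec:two} imitates
the generating functions of symplectic geometry. Conjugation by a
$q$-exponential is the quantum mutation of Fock and Goncharov \cite{FoGo}, and
our comparison of two products in Section~\ref{Sec:exp} is modelled on a
twisting theorem of Kontsevich and Soibelman \cite{KoSo}.

\section{Logarithms and partial augmentations}\label{Sec:log}

Throughout, $r\geq2$, $p>2r^3$, and $G$, $H$ have order $p^r$. The field $k$
is finite of characteristic $p$, and $W$ is its ring of Witt vectors, with
Frobenius map $\phi$. We write $\eps$ for the augmentation, $\V$ for the units
of augmentation one, and $I(K)$ for the ideal generated by the $x-1$, $x\in K$.
The \emph{linear part} of $u\in\V(kK)$ is the class of $u-1$ in
$I(K)/I(K)^2=k\otimes K/K'$.

A $p$-group of class less than $p$ is identified with its Lie ring under the
Lazard correspondence \cite[Chapter~10]{Khu}. So $x+y$ and $[x,y]$ are the Lie
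operations, conjugation by $x$ is $\Ad(x)=\exp(\mathrm{ad}\,x)$, and
$\Omega_j(K)=\{x:p^jx=0\}$. When needed, $[x]$ denotes $x$ as a basis element
of a group ring.

A general reference for logarithms is \cite[Chapters~2 and~6]{Oli}. Let $\tau$
be the projection of a group ring onto its quotient by additive commutators.
The coordinates of $\tau(u)$ are the partial augmentations $\eps_x(u)$. Set
$\Phi(\alpha[x])=\phi(\alpha)[px]$ on this quotient; in characteristic $p$ this
is the $p$-th power map. The map $\tau\log$ is a homomorphism on $1+I(K)\subset
WK$, and $\Gamma=(1-\Phi/p)\tau\log$ has integral values, by the theorem of
Oliver and Taylor.

Let $Z\leq\Z(K)$ be elementary abelian. The ideal $I(Z)$ of $WK$ has divided
powers, since $(z-1)^p\in p(z-1)WZ$ for $z\in Z$. If $|Z|\leq p^r$ and
$d\geq2r$, then $I(Z)^{r(p-1)+1}\subset pI(Z)$ gives $I(Z)^{dl}\subset
p\,l!\,WK$ for $l\geq p$. Hence, lifting $u\in\V(kK/I(Z)^d)$ to $\tilde u\in
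WK$, we get a homomorphism
\[ \ell(u)=\tau\log\tilde u \quad\text{modulo}\quad
\cI=\tau\bigl(pWK+I(Z)^d\bigr). \]
It vanishes on $K$. Integrality of $\Gamma$ gives
\begin{equation}\label{E:frob}
\Phi^i\tau\log\tilde u\equiv p^i\,\tau\log\tilde u \pmod p\qquad(i\geq1).
\end{equation}

\begin{lemma}\label{L:log}
Let $|K|\leq p^r$, $2r<d<p$, $B=kK/I(Z)^d$ and $u\in\V(B)$.
\begin{enumerate}
\item[(i)] If $u$ lies in the image of $k\Z(K)$ and is a product of
commutators of units of $B$, then $u\in\Z(K)\cap K'$.
\item[(ii)] Modulo $I(Z)^{d-1}$, each central element of $B$ comes from the
center of $kK$. If $u$ is central, then modulo $\cI$, $\ell(u)$ is supported
on elements which are central modulo $Z$.
\item[(iii)] Let $\lambda\in\Hom(K/Z,\FF_p)$, let $D_\lambda$ be the
derivation $x\mapsto\lambda(x)x$, and let $\xi=\tau(D_\lambda(u)u^{-1})$. Then
$\xi-\Phi\xi$ is the reduction of
$\sum_{\lambda(x)\neq0}\lambda(x)\eps_x(\log\tilde u)[x]$, a sum over conjugacy
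classes with integral coefficients.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $\tilde u\in W\Z(K)$. Then $\log\tilde u\in pW\Z(K)+I(Z)^d$, so its
exponential exists and maps to $1$ in $B$. It differs from $\tilde u$ by a
normalized torsion unit of $W\Z(K)$, which is a group element
\cite[Theorem~7.3]{Oli}. This element is trivial modulo $K'$.

(ii) Consider the component of a central element on a coset $xZ$. If $x$ is
conjugate to $xz$ with $1\neq z\in Z$, the component is annihilated by $z-1$,
so lies in $I(Z)^{d-1}$. The other components add up to a combination of class
sums. Thus $u=u_0(1+j)(1+\eta)$, where $u_0\in k\Z(K)$, $j$ is a combination of
noncentral class sums, and $\eta\in I(Z)^{d-1}$ is central.

We claim that $j^p=0$ in $kK$. Give the $l$-th term of the series
$\Omega_1(K)\geq[\Omega_1(K),K]\geq\dotsb$ weight $l$. This defines a
multiplicative filtration $F^l$ of $kK$ by ideals, with $F^l=0$ for
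$l>(p-1)r^2$. For noncentral $x$, choose $a\notin\Cen_K(x)$ normalizing
$\Cen_K(x)$ with $pa\in\Cen_K(x)$. Then $[a,x]\in\Omega_1(K)$. The class sum of
$x$ is a sum of conjugates of $(\Ad(a)-1)^{p-1}[x]\in F^{p-1}$, which proves
the claim.

So $\log(1+\tilde j)$ is integral and central for a central lift $\tilde j$,
and its noncentral partial augmentations are divisible by $p$. Finally,
$\ell(1+\eta)\equiv\tau(\eta)$, and an orbit of more than one coset of $Z$
contributes zero to $\tau(\eta)$.

(iii) Lift $\lambda$ to a $\ZZ$-valued homomorphism on a free group mapping
onto $K$. In its group ring we have
$\lambda(x)\eps_x(v^l)=l\,\eps_x(D_\lambda(v)v^{l-1})$. Hence the stated sum
reduces to $D_\lambda^{p-1}\xi$. The operator $D_\lambda-D_\lambda(u)u^{-1}$ on
$B$ is conjugate to $D_\lambda$, so equals its $p$-th power. Jacobson's formula
now gives $\xi=\Phi\xi+D_\lambda^{p-1}\xi$.
\end{proof}

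\begin{lemma}\label{L:ret}
Let $A$ be a finite abelian group of exponent $p^t$.
\begin{enumerate}
\item[(i)] There is an $\mathrm{Aut}(A)$-homomorphism
$\rho_A:\V(kA)\to W\otimes A$ with $\rho_A(a)=1\otimes a$ for $a\in A$. It is
trivial on $1+I(\Omega_1(A))^2$, and agrees with the linear part modulo
$\Omega_{t-1}(A)$.
\item[(ii)] Let $C$ be a finite abelian $p$-group with divisible hull
$C_\infty$. There is a homomorphism $\hat\rho:\V(k[C\times A])\to
W\otimes(C_\infty\times A)$ which lifts $\rho_A$, is trivial on
$1+I(\Omega_1(C))^2$, and commutes with the automorphisms
$(c,a)\mapsto(c+\mu(a),a)$ for $\mu\in\Hom(A,C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The linear map $\varpi(\alpha[a])=\alpha\otimes a$ is a homomorphism on
$1+I(A)\subset WA$. Suppose that $\vartheta$ is an additive map with
\begin{equation}\label{E:theta}
\vartheta\circ(p-\Phi)=p\varpi.
\end{equation}
Then $\varpi-\vartheta\Gamma$ vanishes on each $\exp(p\xi)$, so it descends to
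$\V(kA)$. For $a$ of order $p^e$, put
\[ \vartheta(\alpha[a])=\vartheta_e(\alpha)\otimes a,\qquad
\vartheta_e=-(\phi^{-1}+\phi^{-2}+\dotsb+\phi^{e-t}). \]
Then \eqref{E:theta} holds, and $\vartheta_t=0$. On each coset of
$\Omega_1(A)$ a single $\vartheta_e$ can be used, so $\vartheta$ annihilates
$I(\Omega_1(A))^2$. This ideal contains $\Gamma(1+I(\Omega_1(A))^2)$, by the
divided powers. This proves (i).

For (ii), let $\vartheta_C$ be the map just defined for $C$. For $a$ of order
$p^e$ put
\[ \vartheta(\alpha[(c,a)])=\vartheta_e(\alpha)\otimes(c,a)
+\lambda_e(\alpha,p^ec), \]
where $\lambda_0(\alpha,c)=\vartheta_C(\alpha[c])-\vartheta_0(\alpha)\otimes c$,
and $\lambda_e(\alpha,c)\in W\otimes C_\infty$ is chosen additive in $\alpha$
with $p\lambda_e(\alpha,c)=\lambda_{e-1}(\phi\alpha,c)$. Again \eqref{E:theta}
holds. For $e\geq1$ the term $\lambda_e$ is unchanged when $c$ is altered by an
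element of $\Omega_e(C)$, and the assertions follow.
\end{proof}

\section{Kernels of class two}\label{Sec:two}

Let $N\trianglelefteq G$ and $M\trianglelefteq H$, with an identification
$G/N=H/M=P$. Let $Z_G\leq N$ and $Z_H\leq M$ be elementary abelian and central
in $G$ and $H$, respectively. A \emph{graded isomorphism of precision}
$d\geq2$, with kernel $N$, is an isomorphism of $k$-algebras
\[ \varphi:kH/I(Z_H)^d\longrightarrow kG/I(Z_G)^d \]
which maps $Z_H$ onto $Z_G$ and respects the gradings by $P$. It is
\emph{exact} if $Z_G=1$. We shall write $kN$, $k\Z(N)$, etc.\ also for the
images in these quotients.

\begin{proposition}\label{P:two}
Let $\varphi$ be a graded isomorphism of precision $2$, with $[k:\FF_p]$ odd.
Suppose that $M$ and $N$ have class at most two and $\varphi(M')=N'$. Then
$H\cong G$.
\end{proposition}

The proof takes up this section. Identify $C=N'Z_G$ with $M'Z_H$ via
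$\varphi$, and set $R=kC/I(Z_G)^2$. The $P$-modules $\bar N=N/C$ and $\bar
M=M/C$ carry alternating forms $\omega$ with values in $C$, given by the Lie
brackets.

Let $G^-$ be $G$ with the inverted embedding of $C$, and let $\circ$ denote the
fibre product over $P$ with the copies of $C$ amalgamated. The double action
$(g,h)b=gb\varphi(h)^{-1}$ makes $kN$ a module $L^+$ for $G\circ H^-$.
Exchanging sides gives a module $L^-$ for $G^-\circ H$. For signs
$\epsilon=(\epsilon_1,\dotsc,\epsilon_l)$, the tensor product $L^\epsilon$ of
the $L^{\epsilon_j}$ over $R$ is a module for
\[ Q^\epsilon=G^{\epsilon_1}\circ\dotsb\circ G^{\epsilon_l}\circ
H^{-\epsilon_1}\circ\dotsb\circ H^{-\epsilon_l}. \]
Suppose that $\ZZ_p^l=U_1\oplus U_2$, with both summands totally isotropic for
$\sum\epsilon_jx_j^2$. Then $C$ and the images of $N\otimes U_1$ and $M\otimes
U_2$ generate an abelian normal subgroup $\cA$ of $Q^\epsilon$.

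\begin{lemma}\label{L:split}
The module $L^\epsilon$ is free of rank one over $k\cA/I(Z_G)^2$, and
$Q^\epsilon$ splits over $\cA$.
\end{lemma}
\begin{proof}
Modulo the radical of $R$, the module is $k[\bar N^l]$, on which $\cA$ acts by
multiplication with units. Their linear parts span $k\otimes\bar N^l$. So $1$
generates $L^\epsilon$, and freely so by comparison of $R$-ranks. The action of
$Q^\epsilon$ on this generator shows that the extension class dies in
$H^2(Q^\epsilon/\cA,\V(k\cA/I(Z_G)^2))$. Now apply $\rho_\cA$, followed by a
$\ZZ_p$-linear retraction $W\to\ZZ_p$.
\end{proof}

\begin{lemma}\label{L:isom}
The $P$-modules $\bar M$ and $\bar N$ are isometric.
\end{lemma}
\begin{proof}
Consider finite $\ZZ_pP$-modules $X$ with an equivariant alternating form
$\omega$ with values in $C$, possibly degenerate. Write $X^-$ for $X$ with the
form negated. Call a $P$-homomorphism $u:X\to\V(kX)$ a \emph{section} if it has
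the following property. For some finite abelian $p$-group $\hat C\geq C$, with
$\hat R=k\hat C/I(Z_G)^2$, it lifts to a crossed homomorphism $\hat
u:X\to\V(\hat RX)$, where $a\in X$ acts by $[y]\mapsto[\omega(a,y)][y]$. No
equivariance is required of $\hat u$. The linear part of $u$ is an endomorphism
of $k\otimes X$, the \emph{Hessian}. It preserves the image of each
$\Omega_j(X)$. We record four facts.

(a) Products of sections are sections. Call $P$-homomorphisms $f:X\to X_1$ and
$g:X_1\to X$ \emph{adjoint} if $\omega(fy,a)=\omega(y,ga)$. For such a pair,
$f\circ u\circ g$ is a section on $X_1$. Also, a $P$-endomorphism $s$ for which
$\omega(a,sb)$ is symmetric is a section, with lift $[\frac12\omega(a,sa)][sa]$.

(b) If $u$ is a section and $s=\rho_X\circ u$, then $\omega(a,sb)$ is
symmetric. Indeed, $\hat\rho\hat u(a)=(c_a,sa)$ is a crossed homomorphism, so
$c_{a+b}-c_a-c_b=\omega(a,sb)$.

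(c) Let $u$ be a section on $X\perp X_1$ whose Hessian has invertible
$(X_1,X_1)$-block. Then the Schur complement of this block is the Hessian of a
section on $X$. To see this, twist the action of $X\times X_1$ on $\hat
R[X\times X_1]$ by $\hat u$. As in Lemma~\ref{L:split}, this module is free of
rank one over $\hat RX\otimes kX_1$, where $\hat RX$ acts by multiplication and
$X_1$ by the twisted action. So the $X_1$-coinvariants are free of rank one
over $\hat RX$, and the action of $X$ on them is given by a crossed
homomorphism. This lifts the equivariant map
$X\to k[X\times X_1]/(u(X_1)-1)\cong kX$ induced by $u$.

(d) Let $\lambda:k\otimes\bar M\to k\otimes\bar N$ be induced by $\varphi$.
There is a section on $\bar N\perp\bar M^-$ with Hessian
$-\frac12\left(\begin{smallmatrix}0&\lambda\\ \lambda^{-1}&0
\end{smallmatrix}\right)$. Take $\epsilon=(+,-)$, $U_1=\ZZ_p(1,1)$ and
$U_2=\ZZ_p(1,-1)$. Choose $\hat C$ so that the additive extensions $M$ and $N$
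split after pushing out along $C\to\hat C$. Then $\hat R\otimes_RL^\epsilon$ is
free of rank one over $\hat R[\bar N\times\bar M]$. The elements
$(\frac a2,-\frac a2)$ for $a\in\bar N$ and $(\frac a2,\frac a2)$ for $a\in\bar
M$ form an abelian group. Its action on the generator gives the required
crossed homomorphism.

Now let $X=\bar M\perp\bar N$. The adjoint pairs form a subring $\cR$ of
$\End(X)\times\End(X)^{\rm op}$, with involution $(f,g)^*=(g,f)$. Let $\cE$ be
the $k$-algebra of pairs of endomorphisms of $k\otimes X$ generated by the
image of $\cR$ and by $(\lambda,\lambda^{-1})$ and $(\lambda^{-1},\lambda)$,
both extended by zero.

Say that a pair $(f,g)$ is \emph{realized} if
$\left(\begin{smallmatrix}0&f\\ g&0\end{smallmatrix}\right)$ is the Hessian of
a section on $X\perp X^-$. The generators of $\cE$ are realized, by (a) and
(d). If $(f,g)$ and $(f_1,g_1)$ are realized, (a) gives a section on $X\perp
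X^-\perp X\perp X^-$ with Hessian
\[ (a_1,a_2,a_3,a_4)\mapsto(fa_2,\;ga_1-a_3,\;f_1a_4-a_2,\;g_1a_3). \]
Eliminating the middle summands by (c) shows that $(ff_1,g_1g)$ is realized. So
realized pairs span $\cE$. Let $e=e^*=e^2\in\cR$, let $eX$ have exponent $p^t$,
and call $eX/\Omega_{t-1}(eX)$ its top. By (a), (b) and
Lemma~\ref{L:ret}(i), applied to $eX\perp eX^-$:
\begin{equation}\label{E:top}
\text{$e\cE e$ and $k\otimes e\cR e$ induce the same algebra of pairs on the
top of $eX$.}
\end{equation}

Self-adjoint idempotents $e_1,e_2$ are called equivalent if $e_1=v^*v$ and
$e_2=vv^*$ for some $v$. In a finite ring with involution in which $2$ is
invertible, such idempotents and their equivalences lift modulo the radical.
Over the semisimple quotient they are classified by ranks and discriminants
(see \cite[Chapters~7 and~10]{Sch}). So cancellation holds, and equivalence
descends along extensions of odd degree.

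We show, by induction on the exponent of $(e_1+e_2)X$, that orthogonal
self-adjoint idempotents $e_1,e_2\in\cR$ which are equivalent in $\cE$ are
equivalent in $\cR$. By \eqref{E:top} and descent, they are equivalent in the
image of $(e_1+e_2)\cR(e_1+e_2)$ on the top. Lifting gives orthogonal
decompositions $e_j=e_j'+e_j''$, with $e_1'$ and $e_2'$ equivalent in $\cR$,
and $e_1''$, $e_2''$ zero on the top. By cancellation, $e_1''$ and $e_2''$ are
equivalent in $\cE$, and induction applies.

The projections onto $\bar M$ and $\bar N$ are equivalent in $\cE$ by means of
$(\lambda,\lambda^{-1})$, and an equivalence between them in $\cR$ is an
isometry.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:two}]
Let $T$ be a finite $p$-group with a homomorphism to $P$, and let $\psi$ be a
complex character of $H^2(T,C)$. Let $\alpha_G\in H^2(G/C,C)$ be the class of
$G$, and put
\[ \Sigma_G=\sum_f\psi(f^*\alpha_G), \]
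where $f$ runs over the homomorphisms $T\to G/C$ over $P$. We claim that
$\Sigma_G=\Sigma_H$.

The set of these $f$ is empty or a torsor under $Z^1(T,\bar N)$. From
$xy=x+y+\frac12[x,y]$ in $N$ we obtain
\[ (af)^*\alpha_G=f^*\alpha_G+\partial_f(a)+\tfrac12\,\omega(a\cup a)
\qquad(a\in Z^1(T,\bar N)). \]
Here $\partial_f$ is the connecting map of the sequence $0\to C\to N\to\bar
N\to0$ of additive groups, on which $T$ acts through $f$. Call $f$ critical if
$\psi\partial_f$ is trivial. Completing the square shows that $\Sigma_G=0$ if
no $f$ is critical. If $f$ is critical, then
\[ \Sigma_G=\psi(f^*\alpha_G)\,\gamma,\qquad
\gamma=\sum_a\psi\bigl(\tfrac12\omega(a\cup a)\bigr). \]
The quadratic Gauss sum $\gamma$ satisfies $\gamma^4>0$. By
Lemma~\ref{L:isom}, it is the same for $G$ and $H$.

Take $\epsilon$, $U_1$, $U_2$ as in (d). Exchanging the two copies of $G$ and
the two copies of $H$ is an involution of $Q^\epsilon$ which inverts $C$ and
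preserves $\cA$. The number of complements to $\cA$ is a power of $p$, so one
of them is invariant. Its fixed points form a complement to $\bar N$ in
$G/C\times_PH/C$, that is, the graph of a homomorphism $f_0:H/C\to G/C$ over
$P$. The $(-1)$-eigenspace in the Lie ring of the kernel of $Q^\epsilon\to P$
is the sum of copies of $N$ and $M$ meeting in $C$, and it meets $\cA$ in $M$.
Projection along the complement gives an additive map $N\to M$ which is $\pm1$
on $C$, and is equivariant when $H/C$ acts on $N$ through $f_0$. Hence if $f$
is critical for $H$, then $f_0f$ is critical for $G$. By symmetry, $\Sigma_G=0$
if and only if $\Sigma_H=0$.

Next take $\epsilon=(+,+,+,+)$, which is possible since the sum of four squares
is a hyperbolic form over $\ZZ_p$. The sum attached to $Q^\epsilon$ is
$(\Sigma_G\overline{\Sigma_H})^4$. As $Q^\epsilon$ splits over $\cA$, the terms
belonging to a fixed map $T\to Q^\epsilon/\cA$ are the values of a character of
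$Z^1(T,\cA/C)$. So $(\Sigma_G\overline{\Sigma_H})^4\geq0$. If both sums are
nonzero, their quotient is a root of unity of $p$-power order, which must
therefore be $1$. The claim is proved.

By Fourier inversion, every extension of $T$ by $C$ has as many homomorphisms
to $G$ as to $H$ which lie over $P$ and are the identity on $C$. Sorting these
by their kernels, induction on $|T|$ gives the same for injective
homomorphisms. The extension $G$ itself therefore embeds in $H$.
\end{proof}

\section{Refinement of gradings}\label{Sec:ref}

Let $\varphi$ be a graded isomorphism with kernel $N$. Put $A=kG/I(Z_G)^d$, let
$B$ be the image of $kN$ in $A$, and let $V=k\otimes N/N'$. Graded derivations
$E$ of $A$ correspond to cocycles $e\in Z^1(G,B)$ for the conjugation action,
via $E(g)=e(g)g$.

Let $0\neq\chi\in\Hom(N/Z_G,\FF_p)$ be $G$-invariant. Extend $\chi$ to a
function $G\to\FF_p$ with $\chi(ng)=\chi(n)+\chi(g)$, and put $D(g)=\chi(g)g$.
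There is a function $\beta:P\times P\to\FF_p$ such that
\begin{equation}\label{E:leib}
D(ab)=D(a)b+aD(b)+\beta(\deg a,\deg b)\,ab
\end{equation}
for homogeneous $a,b\in A$. Under $[D,\,\cdot\,]$, graded derivations decompose
into \emph{weights} $\nu\in\FF_p$. Weight $\nu$ means that $e$ takes values in
the span of $\{y\in N:\chi(y)=\nu\}$.

For $h\in H$ put $\chi_H(h)=\eps D\varphi(h)$. On $M$, this is an $H$-invariant
homomorphism to $k$ which vanishes on $Z_H$. Define
$D_\varphi(\varphi(h))=\chi_H(h)\varphi(h)$. Then $D_\varphi$ also satisfies
\eqref{E:leib}, so
\[ E_\varphi=D_\varphi-D \]
is a graded derivation with $\eps E_\varphi=0$. Such a derivation induces an
endomorphism of $V$, its linear part. If $E_\varphi=0$, each $\varphi(h)$ is an
eigenvector of $D$, and so $\varphi$ is graded with kernel $\ker\chi$.

Fix a flag in $V$. The graded automorphisms $\theta$ with $\eps\theta=\eps$ and
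$\eps D\theta=\eps D$ which act trivially on the factors of the flag form a
unipotent algebraic group. Let $\cU$ be a closed subgroup defined over $k$,
with its reduced structure. For $\theta\in\cU(\bar k)$ we have
$D_{\theta\varphi}=\theta D_\varphi\theta^{-1}$ and $D_\theta=\theta
D\theta^{-1}$. Call a derivation $E$ \emph{integrable} if $\cU(k[[s]])$
contains an element $1+sE+\dotsb$. Let $\fm$ be the $\bar k$-span of the
integrable derivations which are homogeneous of nonzero weight.

\begin{proposition}\label{P:ref}
Suppose that for all $\theta\in\cU(\bar k)$ and
$\psi\in\{\theta,\theta\varphi\}$, the components of $E_\psi$ of nonzero weight
lie in $\fm$, and the linear part of $E_\psi$ is zero on the factors of the
flag. Then over some extension of $k$ of odd degree there is a graded
isomorphism of the same precision with kernel $\ker\chi$.
\end{proposition}
\begin{proof}
Let $\fn$ be spanned by the homogeneous graded derivations $E$ with $\eps E=0$
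whose linear part is zero on the factors of the flag. It is a restricted Lie
algebra of nilpotent operators, normalized by $D$, and it contains $\fm$ and
all $E_\psi$. Let $\fn_j$ be its lower $p$-central series, and let
$\mathrm{pr}$ be the projection onto the nonzero weights.

We have $D^p=D$, so $D_\psi^p\in D+\fn$. Applying $\eps$ shows that the
eigenvalues of $D_\psi$ lie in $\FF_p$, that is, $D_\psi^p=D_\psi$. An element
$D+E\in D+\fn$ which equals its $p$-th power is determined by $\mathrm{pr}(E)$.
For if two such elements differ by $F\in\fn_j$ of weight zero, Jacobson's
formula gives $F\equiv(\mathrm{ad}\,D)^{p-1}F=0$ modulo $\fn_{j+1}$.

Consider the two morphisms $\cU\to\fm$ given by
$\theta\mapsto\mathrm{pr}(E_{\theta\varphi})$ and
$\theta\mapsto\mathrm{pr}(E_\theta)$. On $\fm\subset\mathrm{Lie}(\cU)$, their
differentials at $1$ have the form $F\mapsto\mathrm{pr}[F,D+E]$ with $E\in\fn$.
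The filtration $\fn_j$ shows that these are injective. So both morphisms are
dominant, and their images meet. Hence $\theta D_\varphi\theta^{-1}=D$ for some
$\theta\in\cU(\bar k)$.

These $\theta$ form a coset of a unipotent group, and the number of its
components is a power of $p$. So Frobenius has an orbit of odd length on the
components, and Lang's theorem gives a point over an extension of odd degree.
\end{proof}

Linear parts will be controlled as follows. Let $\lambda\in\Hom(N/Z_G,\FF_p)$,
and let $F$ be the derivation of $B$ formed like $E_\varphi$, with $\lambda$ in
place of $\chi$. If $\lambda$ is $G$-invariant, $F$ is defined on $A$. The
operators $D$ and $D_\lambda$ commute, and so do $D+E_\varphi$ and
$D_\lambda+F$. Applying $\eps$ to the last commutator gives
\begin{equation}\label{E:lin}
\eps D_\lambda E_\varphi=\eps DF=\eps[D,F].
\end{equation}
On $V$, the left side is $\lambda$ composed with the linear part of
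$E_\varphi$. The right side involves only derivations of nonzero weight.

\section{Thin elements}\label{Sec:thin}

Call $y\in G$ \emph{thin} if the additive group $[y,G]$ is cyclic. For
$N\trianglelefteq G$, put $\Omega=\Omega_1(\Z(N))$, and call a graded
derivation \emph{deep} if its cocycle has values in $I(\Omega)^{r+1}$. A deep
derivation $E$ raises the $I(\Omega)$-adic degree by at least $r$, and
$I(\Omega)^{rp}=0$. Hence $\sum_{j<p}s^jE^j/j!$ is an automorphism.

\begin{lemma}\label{L:cores}
Let $y\in N$, let $K_1$ be the stabilizer of $y\Omega$ in $G$, and let
$V_y=y\,k\Omega/yI(\Omega)^{r+1}$. Let $K\trianglelefteq K\langle a\rangle\leq
K_1$, with $K$ of index $p$ in $K\langle a\rangle$. Then $a^p\in\Cen_G(y)$. If
$e\in Z^1(K,V_y)$ and $e(a^p)=0$, the corestriction of $e$ to $K\langle
a\rangle$ vanishes.
\end{lemma}
\begin{proof}
We have $[pa,y]\in p\Omega=0$. The corestriction is represented by a cocycle
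with value $e(a^p)$ at $a$, whose restriction to $K$ is
$\sum_{j<p}a^je=(a-1)^{p-1}e$. Give weights $1,\dotsc,r$ to a basis of $\Omega$
adapted to a central series of $G$. This shows that $V_y$ has a $K_1$-series of
length at most $r^2+1$ with trivial factors. Since $(a-1)^r$ annihilates
$\Hom(K,k)$, the operator $(a-1)^{r(r^2+1)}$ annihilates $Z^1(K,V_y)$. Finally
$r(r^2+1)\leq p-1$.
\end{proof}

Suppose from now on that $\FF_pH\cong\FF_pG$. Among all exact graded
isomorphisms over fields of odd degree, choose one whose kernel $N_0$ has least
order. Let $M_0$ be the corresponding subgroup of $H$. The situation is
symmetric in $G$ and $H$.

\begin{proposition}\label{P:thin}
The group $N_0$ is generated by thin elements, and
$\Omega_1(N_0)\leq\Z(N_0)$.
\end{proposition}
\begin{proof}
Let $N=N_0$. With $K_1$ as in the lemma, let $\mathcal{T}$ be the set of $y\in
N$ such that $|K_1:\Cen_G(y)|\leq p$ and $\Cen_G(y)$ contains every element of
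order $p$ of $K_1$. By Shapiro's lemma, $H^1(G,kN)$ is spanned by
corestrictions of cocycles $\mu\cdot y$, with $y\in N$ and
$\mu\in\Hom(\Cen_G(y),k)$. If $y\notin\mathcal{T}$, such a class dies modulo
$I(\Omega)^{r+1}$. Indeed, if $|K_1:\Cen_G(y)|=p$, we can apply the lemma with
$a^p=1$. If the index is larger, a first corestriction along index $p$ gives a
cocycle vanishing on $\Cen_G(y)$, by the proof of the lemma, and a second gives
zero. So the class is represented by a deep derivation.

Suppose that $\mathcal{T}$ does not generate $N$. Choose a $G$-invariant
$\chi\neq0$ vanishing on $\mathcal{T}$. Take as flag the radical series of the
$G$-module $V$, and take $\cU$ as large as possible. Every graded derivation of
nonzero weight is a sum of homogeneous deep derivations and inner derivations
$\mathrm{ad}\,y$. The latter are integrated by conjugation with $1+s(y-1)$. So
all these derivations lie in $\fm$ and are annihilated by $\eps$.

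By \eqref{E:lin}, the linear part of $E_\psi$ is annihilated by every
$G$-invariant $\lambda$. It commutes with $G$, so it is zero on the factors of
the radical series. Proposition~\ref{P:ref} now contradicts the choice of
$N_0$.

So $\mathcal{T}$ generates $N$. An element $x\in\Omega_1(N)$ with
$[x,N]\leq\Omega$ centralizes $\mathcal{T}$, so lies in $\Omega$. Hence
$\Omega_1(N)=\Omega$. Then $|K_1:\Cen_G(y)|=|\Omega_1([y,G])|$, and the
elements of $\mathcal{T}$ are thin.
\end{proof}

\begin{lemma}\label{L:struct}
We have $N_0=S_1+\dotsb+S_t+\Z(N_0)$, where the $S_l$ are pairwise commuting
nonabelian two-generator subgroups, and each $S_l'$ is cyclic and normal in
$G$. If $y\in N_0$ and $[y,N_0]$ is nonzero and cyclic, it lies in some $S_l'$.
The thin elements of $N_0$ span $N_0/\Z(N_0)$ additively.
\end{lemma}
\begin{proof}
We only use that $N_0$ is generated by elements $y$ with $[y,N_0]$ cyclic. For
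such a noncentral $y$, the $a$ with $[y,a]\in p[y,N_0]$ form the centralizer of
a multiple of $y$, a proper subgroup. So $[y,N_0]$ is generated by the bracket
of $y$ with one of the generators. Choose generators $g,w$ for which $c=[g,w]$
has largest order. Then $[g,N_0]=[w,N_0]=\langle c\rangle$. Hence $S=\langle
g,w\rangle$ satisfies $N_0=S+\Cen_{N_0}(S)$. The components of the generators
in $\Cen_{N_0}(S)$, together with $\Z(S)$, generate this group and have the same
property. Induction gives the decomposition.

If $y=\sum y_l+z$ accordingly, then $[y,N_0]=\sum[y_l,S_l]$. If this is cyclic,
it equals one of the summands. So $G$ permutes the maximal ones among the
$S_l'$. There are fewer than $p$ of them, so all $S_l'$ are normal. The last
assertion holds because $S_l'\leq pS_l+\Z(S_l)$, by nilpotency.
\end{proof}

Suppose that $S=S_l$ has noncentral derived subgroup $C=\langle c\rangle$, of
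order $p^n$. Then $S/\Z(S)$ is additively free of rank two over $\ZZ/p^n$. So
we can choose generators $g,w$ of $S$ modulo $\Z(S)$ with
\begin{equation}\label{E:gw}
[g,w]=c,\qquad c\equiv p^mw\pmod{\Z(N_0)},\qquad 1\leq m<n.
\end{equation}
A \emph{step} replaces $g,c,n,m$ by $pg,pc,n-1,m+1$, keeping $w$, $\Z(N_0)$ and
the other factors. It may be repeated as long as $m<n$. After at most $r$ steps
in all, we arrive at a group of class at most two.

In the rest of the paper, $N$ is a group obtained from $N_0$ by some steps. It
has a decomposition as in Lemma~\ref{L:struct}, and
$\Omega_1(N)=\Omega_1(N_0)=\Omega$. If $N$ has class greater than two, $S$ is a
factor with current data $g,w,c,C,n,m$ as in \eqref{E:gw}. For $y\in N$, write
$[y,w]=\tilde\chi(y)c$ with $\tilde\chi(y)\in\ZZ/p^n$, and let $\chi$ be
$\tilde\chi$ modulo $p$. Then $[y,c]=\kappa(y)c$ with $\kappa=p^m\tilde\chi$.
So $\kappa$ and $\chi$ are $G$-invariant, and the next step leads to the normal
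subgroup $\ker\chi$. Put
\begin{gather*}
z=p^{n-1}c,\qquad x_0=p^{n-m-1}c,\qquad Y=\{y\in N:p^my\in\Z(N)\},\\
Z_G=\Omega_1(N_0')\cap\Z(G),\qquad Z_H=\Omega_1(M_0')\cap\Z(H).
\end{gather*}
Then $z\in Z_G$, $[y,x_0]=\chi(y)z$ for $y\in N$, and $\kappa(Y)=0$. Every
noncentral $y\in N$ is conjugate in $N$ to $yz_1$ for some $1\neq z_1\in Z_G$.

\section{Automorphisms from $q$-exponential series}\label{Sec:exp}

Let $2r<d<p$ and $A=kG/I(Z_G)^d$. Write $\hat C=1+c+\dotsb+c^{p^{n-1}-1}$.

\begin{proposition}\label{P:flow}
Let $1\leq i\leq m$ and $N\leq U\leq G$, with $[U,c]\leq p^iC$. Let $x,b\in N$,
with $[U,x]\leq C$, $[U,b]\leq C$ and $\chi(x)\neq0$. Assume one of the
following:
\begin{enumerate}
\item[(I)] $p^ib=0$, and $h=[x+b]-[x]$;
\item[(II)] $p^ib\in Z_G$, and $h=\sum_l(-1)^{d-l}\binom dl[x+lb]$.
\end{enumerate}
Then $A[[s]]$ has a graded automorphism $\theta=1+sE+\dotsb$ which fixes
$\Z(N)$, is the identity modulo $I(YC)$, and satisfies $\theta(a)\equiv a$
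modulo $I(N)^2$ for $a\in Y$. The derivation $E$ has weight $\chi(x)$, and
modulo $z-1$, the value $e(x_0)$ of its cocycle is a nonzero scalar multiple of
$\hat C\sum_{\sigma\in G/U}\sigma h\sigma^{-1}$.
\end{proposition}
\begin{proof}
Let $R=\{y\in N:[y,N]\leq C\}$, a normal subgroup of $G$ containing $x$ and
$b$. Let $\tilde A=\ZZ_pG/(1+z+\dotsb+z^{p-1})$, and let $\Lambda\supset\cO$ be
the images of $\ZZ_pR$ and $\ZZ_pC$. So $\cO$ is the ring of $p^n$-th roots of
unity. In case (II), we enlarge $\tilde A$ and $\Lambda$ by commuting variables
$t_\sigma$ $(\sigma\in G/U)$, permuted by $G$ and subject to
$([p^ib]\,t_\sigma^{p^i}-1)^d=0$. We then read $[b]$ as $[b]t_U$. These rings
are $\ZZ_p$-free, and $\tilde A$ maps to $A$ with $t_\sigma\mapsto1$.

The ring $\Lambda$ has a second, commutative product
$[y]*[y_1]=[y+y_1]$, which is preserved by the action of $G$. Up to Step~4,
only this product is used. Set $\pi=c^{p^{m-1}}-1$. In case (I) let
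\[ H_j=[p^j(x+b)]+(p-1)[p^jx]-p\,[p^{j-1}(px+b)], \]
the last term being omitted for $j=0$. In case (II) let
$H_j=([p^jb]-1)^d[p^jx]$. In both cases $H_i\in p\Lambda$, and $H_j=0$ for
$j>i$. For a sequence $(a_j)$ put
\[ \langle a_j\rangle=\exp\Bigl(\sum_{j\leq i}a_js^{p^j}H_j/p^j\Bigr). \]
For a function $\zeta$ of $c$, write $\langle\zeta\rangle$ for
$\langle\zeta(c^{p^j})\rangle$. Finally let
\[ \Psi=\langle1/(c-1)\rangle,\qquad
\Theta=\prod_{\sigma\in G/U}\Ad(\sigma)\Psi,\qquad \cM=\Lambda[[s]]*\Theta. \]

\emph{Step 1: integrality.} Let $\zeta\in\ZZ_p[[c-1]]$, and let $X=1+\pi v$
with an indeterminate $v$. We claim that
\begin{gather}
\langle\zeta\rangle\in\Lambda[[s]],\qquad
\langle p^i\zeta/(c-1)\rangle\in1+\pi^{p-1}\Lambda[[s]],\label{E:int1}\\
\bigl\langle\zeta(c^{p^j})(X^{p^j}-1)/(c^{p^j}-1)\bigr\rangle
\in1+v\Lambda[v][[s]].\label{E:int2}
\end{gather}
If $(w_j)$ are the ghost components of a Witt vector with coordinates divisible
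by $s$, then $\exp(\sum w_j/p^j)$ is a product of Artin--Hasse series, hence
integral. Both $(s^{p^j}H_j)$ and $(\zeta(c^{p^j}))$ are ghost vectors, which
gives the first claim. The exponent in the second is divisible by
$p/(c^{p^m}-1)$. This element is divisible by $\pi^{p-1}$ and has $p$-adic
valuation greater than $1/(p-1)$, which gives the second claim.

By the $q$-binomial theorem, the coefficient of $y^j$, $j\leq p^m$, in
$\exp\bigl(\sum_l\frac{(X^l-1)y^l}{l(c^l-1)}\bigr)$ is
\[ \frac{1-X}{1-c^j}\prod_{l=1}^{j-1}\frac{1-Xc^l}{1-c^l}. \]
This lies in $\cO[v]$ for $j<p^m$, and in $(c^{p^m}-1)^{-1}\cO[v]$ for $j=p^m$.
Hence the $(X^{p^j}-1)/(c^{p^j}-1)$, $j\leq m$, are the ghost components of a
Witt vector $(\alpha_0,\dotsc,\alpha_m)$ with $\alpha_j\in\cO[v]$ for $j<m$, and
$(c^{p^m}-1)\alpha_m\in\cO[v]$. The series in \eqref{E:int2} is thus an
integral series times $\exp(\zeta(c^{p^m})\alpha_ms^{p^m}H_m)$. This factor is
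integral too, since $p$ divides $H_m$. At $v=0$ the series is $1$.

\emph{Step 2: $\cM$ is $G$-stable.} Let $\sigma\in U$ map $x$, $b$, $c$ to
$x+k_0c$, $b+k_1c$, $\gamma c$. Then $p^{n-i}\mid k_1$ and $\gamma\equiv1$
modulo $p^i$. Write $\{l\}_c=(c^l-1)/(c-1)$. According to the case, put
\begin{align*}
\xi&=s\{k_0+k_1\}_c[x+b]+(p-1)s\{k_0\}_c[x]-s^p\{k_0+k_1/p\}_{c^p}[px+b],\\
\xi&=s\sum_l(-1)^{d-l}\tbinom dl\{k_0+lk_1\}_c[x+lb].
\end{align*}
Let $\xi_j$ arise from $\xi$ by raising $s$, the $t_\sigma$ and all group
elements to the power $p^j$. Then $\exp(\sum\xi_j/p^j)$ is integral. For $j<n$,
the coefficient of $s^{p^j}/p^j$ in its exponent is
$(\Ad(\sigma)H_j-H_j)/(c^{p^j}-1)$. For $j\geq n$, this coefficient is zero in
case (I). In case (II) it is a multiple of $([p^jb]-1)^{d-1}$, hence of
$p^{(j-i)(d-1)}$, hence of $p^{j+1}$.

So replacing $H_j$ by $\Ad(\sigma)H_j$ multiplies $\Psi$ by an integral series.
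The same is true of replacing $c$ by $c^\gamma$ in the denominators, by
\eqref{E:int1}, because
\[ \frac1{c^\gamma-1}-\frac1{c-1}=\frac{p^i\zeta_1}{c-1}+\zeta_2
\qquad\text{with }\zeta_1,\zeta_2\in\ZZ_p[[c-1]]. \]
It follows that $\Ad(\sigma)\Theta=u_\sigma*\Theta$ with $u_\sigma\in
1+s\Lambda[[s]]$, for all $\sigma\in G$.

We note two congruences. If $c$, $[b]$ and the $t_\sigma$ are set equal to $1$,
the Artin--Hasse factors above become exponentials of multiples of $ps[x]$. So
\begin{equation}\label{E:u1}
u_\sigma\equiv1\pmod{p,\;t_\sigma-1,\;I(C),\;I(Y\cap R)}.
\end{equation}
If $\sigma\in Y$, we can take $\gamma=1$, and $p\mid k_0$. In case (I) also
$p^2\mid k_1$, as $p^{i-1}b\in\Omega$ is central in $N$. So $\xi$ is divisible
by $p$ modulo $c-1$, and
\begin{equation}\label{E:u2}
\text{$u_\sigma$ is a $p$-th power modulo $(p,c-1)$, for $\sigma\in Y$.}
\end{equation}

\emph{Step 3: two estimates.} Let $\delta=s\,\partial/\partial s$. By
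\eqref{E:int2}, $\Theta(Xs)/\Theta(s)$ has coefficients in $\Lambda[v]$.
Comparing coefficients of $v^j$ gives
\begin{equation}\label{E:est1}
\tbinom\delta j\cM\subset\pi^{-j}\cM.
\end{equation}
Let $a\in R$ and $J=\Ad(a)^{p^m}$. Then $J$ fixes $b$, and $JH_j=X^{p^j}H_j$
with $X$ a power of $c^{p^m}$, so that $v\in\pi^{p-1}\cO$. Also $Jc=c^\gamma$
with $\gamma\equiv1$ modulo $p^{2m}$, and then
\[ \frac1{c^\gamma-1}-\frac1{c-1}
=\frac{p^m\zeta_1+(c^{p^m}-1)\zeta_2}{c-1}
\qquad\text{with }\zeta_1,\zeta_2\in\ZZ_p[[c-1]]. \]
By Step~1, $J\Theta/\Theta\equiv1$ modulo $\pi^{p-1}$. The same congruence
holds for $J\pi/\pi$ and for $J[y]/[y]$, $y\in R$. Hence
\begin{equation}\label{E:est2}
(J-1)^j\cM\subset\pi^{(p-1)j}\cM.
\end{equation}

\emph{Step 4: comparison of the two products.} For $y,a\in R$, each iterated
bracket of $y$ and $a$ is, up to sign, a monomial in $\kappa(y)$ and
$\kappa(a)$ times $[y,a]$. So the Campbell--Hausdorff formula can be written
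\[ ya=a+\Ad(a)^{\lambda}y, \]
where $\lambda$ is a polynomial over $\ZZ_p$ in $\kappa(y)$ and $\kappa(a)$ of
degree less than $n$. On the support of the coefficient of $s^l$ in $\Theta$,
the function $\kappa$ has the value $l\kappa(x)$. Therefore, with $\cdot$
denoting the group product,
\[ ([y]*\Theta)\cdot[a]=[a]*\Ad(a)^{\lambda_0}
\sum_{j\geq0}\tbinom{f(\delta)}j(J-1)^j([y]*\Theta), \]
where $\lambda_0\in\ZZ_p$ depends only on $a$, and $f$ is a polynomial over
$\ZZ_p$ of degree less than $n\leq p-2$. Now $\binom{f(\delta)}j$ is an integral
combination of the $\binom\delta l$ with $l\leq(p-2)j$. By \eqref{E:est1} and
\eqref{E:est2}, the $j$-th term of the sum lies in $\pi^j\cM$.

So $\cM$ is a right $\Lambda[[s]]$-module for the group product. As
$\Theta\equiv1$ modulo $s$, Nakayama's lemma gives
$\cM=\Theta\cdot\Lambda[[s]]$. Hence $\sigma\Theta\sigma^{-1}=\Theta\cdot
u_\sigma'$ with $u_\sigma'\in1+s\Lambda[[s]]$. Conjugation by $\Theta$ is
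therefore an automorphism of $\tilde A[[s]]$, with
$\Theta^{-1}\sigma\Theta=u'_\sigma\sigma$. It fixes $\Z(N)$ and the $t_\sigma$,
so it induces a graded automorphism $\theta$ of $A[[s]]$.

By the last displayed formula, $u_\sigma'$ is carried to $u_\sigma$, modulo
$(p,c-1,t_\sigma-1)$, by the automorphism $[a]\mapsto[a]u_a^{\lambda_0}$ of
$\FF_p[R/C][[s]]$. By \eqref{E:u1}, this automorphism preserves $I(Y\cap R)$ and
the augmentation ideal. So \eqref{E:u1} and \eqref{E:u2} hold for $u_\sigma'$
as well, which gives the stated congruences for $\theta$.

Finally, $e(\sigma)$ is the reduction of $(\Ad(\sigma)-1)\Theta_1$, where
$\Theta_1=\sum_{\sigma}\Ad(\sigma)\bigl(H_0/(c-1)\bigr)$. The element $x_0$
acts on $\Theta_1$ as multiplication by $z^{-\chi(x)}$, and
$(z^{-\chi(x)}-1)/(c-1)\equiv-\chi(x)\hat C$ modulo $z-1$. The proposition is
proved.
\end{proof}

\section{Noncentral cyclic derived subgroups}\label{Sec:end}

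First we match the centers.

\begin{lemma}\label{L:cent}
\begin{enumerate}
\item[(i)] The exact isomorphism with kernel $N_0$ induces a graded isomorphism
of precision $p-1$ with respect to $Z_H$ and $Z_G$.
\item[(ii)] Let $2r<d<p-1$. A graded isomorphism of precision $d+1$ with kernel
$N$ induces one of precision $d$ which maps $k\Z(M)$ onto $k\Z(N)$, and
$\Z(M)\cap M'$ onto $\Z(N)\cap N'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Noncentral class sums of $N_0$ lie in $I(Z_G)^{p-1}$. So by
Lemma~\ref{L:log}(i), $Z_H$ is mapped into $Z_G$ modulo this ideal. The same
holds with $G$ and $H$ exchanged.

(ii) By the last sentence of Section~\ref{Sec:thin}, the center of
$kN/I(Z_G)^{d+1}$ maps into $k\Z(N)$ modulo $I(Z_G)^d$. So $k\Z(M)$ is mapped
into $k\Z(N)$. By Lemma~\ref{L:log}(ii), $\tau$ maps each of these two algebras
isomorphically onto the image of that center in $\tau(kN/I(Z_G)^d)$. So they
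have the same dimension. The last assertion follows from
Lemma~\ref{L:log}(i).
\end{proof}

\begin{proposition}\label{P:step}
Let $N$ have class greater than two, and let $\chi$ be as in
Section~\ref{Sec:thin}. Let $\varphi$ be a graded isomorphism of precision $d$
with kernel $N$, where $2r<d<p$, and suppose that $\varphi(k\Z(M))=k\Z(N)$. Then
over an extension of odd degree there is a graded isomorphism of precision $d$
with kernel $\ker\chi$.
\end{proposition}
\begin{proof}
Take as flag in $V$ the images of
\[ 1\leq\Z(N)\leq Y\leq Y\Cen_N(S)\leq\ker\chi\leq N. \]
The fourth term has the same image as $\Cen_N(S)$, and the last two factors are
spanned by $w$ and $g$. Let $\cU$ consist of all automorphisms allowed in
Section~\ref{Sec:ref} which fix $\Z(N)$. The automorphisms of
Proposition~\ref{P:flow} lie in $\cU(k[[s]])$. For $\theta\in\cU(\bar k)$, both
$\theta$ and $\theta\varphi$ satisfy the hypothesis made on $\varphi$. So it
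suffices to verify the conditions of Proposition~\ref{P:ref} for $E_\varphi$.
We identify the two algebras by means of $\varphi$.

\subsection*{Derivations of nonzero weight}
Let $e$ be a cocycle of weight $\nu\neq0$ which vanishes on $\Z(N)$. Put
$f=e(x_0)$ and $\zeta=z^{-\nu}$. Then $x_0$ acts on the values of $e$ as
$\zeta$. Any $\sigma\in G$ conjugates $x_0$ to some $x_0^\gamma$ with
$\gamma\equiv1$ modulo $p$, and $e(x_0^\gamma)=f$ because $(z-1)^{p-1}=0$ in
$A$. The cocycle identity yields
\begin{equation}\label{E:ham}
(\zeta-1)e(\sigma)=\Ad(\sigma)f-f\qquad(\sigma\in G).
\end{equation}

Suppose first that $f\in I(Z_G)$. If $\sigma\in N$ fixes a coset $yZ_G$, the
component of the right side on this coset lies in $I(Z_G)^2$. So that of
$e(\sigma)$ lies in $I(Z_G)$. By Shapiro's lemma, after subtracting a
coboundary we have $e(N)\subset I(Z_G)$. Modulo $I(Z_G)$, all values of $e$ are
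then $N$-invariant. They are therefore multiples of $\hat C=(c-1)^{p^{n-1}-1}$,
since $y$ is conjugate to all of $yC$ when $\chi(y)\neq0$.

Give $I(Z_G)$ degree $1$ and $c-1$ degree $p^{1-n}$. The derivation raises
degrees by at least $1-1/p$, and elements of degree at least $p-1$ vanish in
$A$. So its truncated exponential is an automorphism, and lies in
$\cU(k[[s]])$.

In general, $f$ is $G$-invariant modulo $z-1$. Suppose that $yZ_G$ lies in the
support of $f$ modulo $I(Z_G)$. Then the stabilizer of $yZ_G$ fixes $y\langle
z\rangle$, so it is $K=\Cen_G(y)\langle x_0\rangle$. Let $f_y$ be the sum of
the conjugates of $y$ by a transversal of $K$ in $G$. Then
$e_y(\sigma)=(\Ad(\sigma)f_y-f_y)/(\zeta-1)$ is defined in $kN$ modulo
$(z-1)^{p-1}$, and is a cocycle with $e_y(x_0)=f_y$. It is the corestriction of
a cocycle on $K$ which vanishes on $\Cen_G(y)$. If $y$ is not thin, then
$K<K_1$, and $e_y$ is cohomologous to a deep cocycle by Lemma~\ref{L:cores}. We
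conclude that
\begin{equation}\label{E:dec}
e=\sum_{y\text{ thin}}h_ye_y+e_0\qquad(h_y\in k),
\end{equation}
where $e_0$ belongs to $\fm$, and is the sum of a coboundary and a cocycle with
values in $I(\Omega)$.

Let $y$ be thin with $\chi(y)\neq0$. Then $[y,N]$ is cyclic and contains the
noncentral group $C$, so it equals $C$. Thus $yC$ is the $N$-class of $y$. As
$C=\Omega_n([y,G])$, its stabilizer in $G$ is $U_y=\Cen_G(p^ny)$. Since
$p^{n-1}w\equiv x_0$ modulo $\Z(N)$, we find
\begin{equation}\label{E:tr}
\tau(e(w))\equiv h\pmod{\tau I(\Omega)},\qquad\text{where }
h=\sum_yh_y\sum_{\sigma\in G/U_y}\tau(\sigma y\sigma^{-1}).
\end{equation}

\subsection*{A congruence for partial augmentations}
Let $a\in M$ with $p^ma\in\Z(M)$. The map $B\to k[\ZZ/p^n]$ induced by
$\tilde\chi$ sends $a$ to a unit of order at most $p^m<p^n$, and such a unit
has linear part zero. So $\chi_H(a)=0$. In particular, $E_\varphi$ vanishes on
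$k\Z(M)=k\Z(N)$. From now on $e$ is the cocycle of $E_\varphi$, and $h$ is the
sum of the elements \eqref{E:tr} belonging to its components of nonzero weight.

Let $N\leq U\leq G$, $1\leq i\leq m$ and $C_*=\Omega_{m-i}(C)$. Suppose that
\begin{equation}\label{E:hyp}
p^iw+b\in U'\quad\text{for some $b\in N$ with $[b,N]\leq C_*$.}
\end{equation}
We claim that in the $U$-coinvariants of $\tau(B/I(C_*))$,
\begin{equation}\label{E:cong}
\Phi^i\tau(e(w))\in k\cdot1.
\end{equation}

By Lemma~\ref{L:log}(i), $C_*$ is also a central subgroup of $M$. We factor it
out, and compute $\ell$ with respect to the group basis $\bar M=M/C_*$. Write
$\sigma\in U$ as $v_\sigma h_\sigma$ with $v_\sigma\in\V(B)$ and $h_\sigma\in
H$. Then $\sigma\mapsto\ell(v_\sigma)$ is a homomorphism from $U$ to the
coinvariants, modulo $\cI$. By \eqref{E:hyp}, $p^i\ell(w)\equiv-\ell(b)$. So by
\eqref{E:frob}, $\Phi^i\tau\log\tilde w\equiv-\ell(b)$ modulo $\cI$. If $i=m$,
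the right side is supported on $\Z(M)$. If $i<m$, it is supported on elements
central modulo $Z_HC_*$, by Lemma~\ref{L:log}(ii), and $Z_HC_*$ has exponent
$p^{m-i}$. In either case, if $p^ia$ lies in the support, then
$p^ma\in\Z(M)$.

Write $\chi_H$ as a $k$-linear combination of $H$-invariant homomorphisms
$\lambda:M\to\FF_p$ which vanish on all $a$ with $p^ma\in\Z(M)$. Then
$\lambda(a)$ depends only on the $H$-class of $p^ia$ modulo $Z_HC_*$. Hence
$\Phi^i$ annihilates the sum in Lemma~\ref{L:log}(iii), formed for $u=w$. So
$\Phi^i\xi=\Phi^{i+1}\xi$ for $\xi=\tau(D_\lambda(w)w^{-1})$, and by iteration
$\Phi^i\xi\in k\cdot1$. As $e(w)=D_\varphi(w)w^{-1}$, the claim \eqref{E:cong}
follows.

\subsection*{The hypothesis \eqref{E:hyp}}
It holds for $i=m$ and any $U$, by \eqref{E:gw}. Now let $x$ be thin with
$\chi(x)\neq0$, let $U=U_x=\Cen_G(x)N$, and define $i\leq m$ by $[U,c]=p^iC$.
We show that \eqref{E:hyp} holds for this pair, and may assume that $i<m$.

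Choose $a\in\Cen_G(x)$ such that $[a,c]$ generates $p^iC$. By
Lemma~\ref{L:struct}, $w$ is a sum of thin elements of $N_0$ and a central one.
As $[x,G]$ is cyclic, some multiple $w_0$ of one of these thin elements has
$[x,w_0]=c$. Then $w_0\in U$, and $\alpha=[a,w_0]\in U'$ satisfies
$[x,\alpha]=[a,c]$. Now $\alpha$ and $c$ both lie in the cyclic group
$[w_0,G]$, and $[x,c]$ generates $p^mC$. So after scaling $a$ we have
$p^{m-i}\alpha=c$. Put $b=\alpha-p^iw$. Then $p^{m-i}b\in\Z(N_0)$.

Let $S_l$ be the factor of $N_0$ from which $S$ arose. The cyclic group
$[w_0,N_0]$ contains the noncentral element $c$, so it lies in $S_l'$. The
$y\in N_0$ with $[y,N_0]\leq S_l'$ form a normal subgroup of $G$, which thus
contains $w_0$, $\alpha$ and $b$. Hence $[b,N_0]\leq\Omega_{m-i}(S_l')=C_*$.

It remains to see that $b\in N$. An element of $N_0$ lies in $N$ if, for each
factor subjected to steps, its bracket with the element $w$ of that factor lies
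in the current derived subgroup of the factor. For $S$ this holds because
$C_*\leq C$. For any other factor the bracket lies in $\Z(N_0)$, and the
central part of the original derived subgroup survives all steps. So
\eqref{E:hyp} holds.

\subsection*{Integrability}
Keep $x$, $U$ and $i$. Let $B_x$ be the additive group of all $b\in N$ with
$p^ib\in Z_G$ and $[U,b]\leq C$. The element $p^ny$ is the same for all $y$
with $p^iy\in p^ix+Z_G+p^iC$. So the thin ones among these $y$ have $U_y=U$ and
lie in $x+B_x+C$, and the stabilizer of this set in $G$ is $U$.

Let $h_x$ be the part of $h$ supported on $x+B_x+C$. The $N$-classes contained
in $p^ix+Z_G+p^iC$ are indexed by $Z_G/\langle z\rangle$. They are fixed by
$U$, and remain distinct modulo $C_*\leq p^iC$. Also $\Phi$ annihilates $\tau
I(\Omega)$. So \eqref{E:tr} and \eqref{E:cong} say that the image of $h_x$
under
\[ [x+b]\mapsto[p^ib]\in k[Z_G/\langle z\rangle] \]
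lies in the $d$-th power of the augmentation ideal. This image is supported on
the subgroup $p^iB_x\langle z\rangle/\langle z\rangle$, so it lies in the
$d$-th power of the augmentation ideal of that subgroup. As $d<p$, this ideal
is generated by the $([p^ib]-1)^d$ with $b\in B_x$.

Consequently $h_x$ is a linear combination of elements of the types (I) and
(II) in Proposition~\ref{P:flow}, with base points in $x+B_x$. Do this for one
set $x+B_x+C$ in each $G$-orbit meeting the support of $h$, and subtract the
corresponding integrable derivations from $E_\varphi$. What remains has no thin
terms in \eqref{E:dec}. So the components of $E_\varphi$ of nonzero weight lie
in $\fm$.

\subsection*{The linear part}
We know that $E_\varphi$ vanishes on $\Z(N)$. The decomposition \eqref{E:dec}
is also valid with $N$ in the role of $G$, that is, for derivations of $B$. For
the elements $y$ occurring there we have $[y,N]=C$. If $\sigma\in\Cen_N(S)$,
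then $[\sigma,y]$ lies in $C\cap\Z(N)\leq pC$, whence $\eps(e_y(\sigma))=0$. So
\eqref{E:lin}, applied to all $\lambda$ vanishing on $\Z(N)$, shows that the
linear part maps the image of $\Cen_N(S)$ into that of $\Z(N)$.

By \eqref{E:cong} with $U=N$ and $i=m$, the element $e(w)$ is constant modulo
$I(YN')$, and its augmentation is zero. So the linear part maps $w$ into the
image of $Y$. Finally $\eps DE_\varphi=\eps[D,E_\varphi]=0$, since $\eps$
annihilates $\fm$. So the linear part has its image in $\ker\chi$.

Thus Proposition~\ref{P:ref} applies, and the proposition is proved.
\end{proof}

We can now prove the Theorem. The case $r\leq1$ is trivial. If $N_0$ is
abelian, Proposition~\ref{P:two} applies at once. Otherwise,
Lemma~\ref{L:cent}(i) gives a graded isomorphism of precision $p-1$ with kernel
$N_0$. Apply Lemma~\ref{L:cent}(ii) and Proposition~\ref{P:step} alternately.
After at most $r$ steps the kernel $N$ has class at most two, and the field
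still has odd degree.

One more application of Lemma~\ref{L:cent}(ii) leaves precision at least
$p-r-2>2r$, and shows that $\Z(M)\cap M'$ is mapped onto $N'$. So $kM$ is
commutative modulo the ideal generated by $I(\Z(M)\cap M')$ and $I(Z_H)^2$.
Hence $M'\leq\Z(M)$, and $M'$ is mapped onto $N'$. By
Proposition~\ref{P:two}, $H\cong G$. \qed

\end{document}
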